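\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}\newcommand{\cT}{\mathcal T}\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}

\begin{document}
\title[Planar right-angled Coxeter groups]{On the quasi-isometric classification of right-angled Coxeter groups with planar defining graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to quasi-isometry all right-angled Coxeter groups with planar defining graphs. In the one-ended case we cut the graph into a finite tree of pieces. Outside six geometric classes, two groups are quasi-isometric exactly when their trees admit a finite bisimulation recording commensurations and scales. This extends the known classification for $\mathcal{CFS}$ graphs. We turn the criterion into an algorithm when no cluster of pieces is entirely arithmetic. We also do so for triangle-free graphs without $K_{2,3}$, where every piece may be arithmetic.
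\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph. The \emph{right-angled Coxeter group} $G_\Gamma$ has a generator of order two for each vertex, and its only other relations say that adjacent vertices commute. The quasi-isometric classification of these groups is open in general; see the survey \cite{Dani}. In this paper we carry it out for all planar graphs.

\subsection{Quasi-isometric classification}

Nguyen--Tran \cite[Theorem 1.1]{NT} classified the groups whose graphs are planar, triangle-free and $\mathcal{CFS}$. These are virtually Seifert or graph manifold groups, and the invariant is a black and white tree up to the bisimilarity of Behrstock--Neumann \cite{BN1}. Haulmark--Nguyen--Tran \cite{HNT} allowed triangles. They left open the groups of mixed manifolds and of manifolds with higher genus boundary.

Two general results cover parts of what remains. Behrstock--Neumann \cite{BN2} classify non-geometric $3$--manifold groups with empty or toral boundary, provided that every component of the union of the hyperbolic pieces contains a non-arithmetic piece. Ha\"issinsky--Luo \cite{HLu} classify Kleinian groups by the existence of a suitable homeomorphism between boundaries. Neither treats non-geometric manifolds glued from arithmetic pieces, or manifolds having both non-peripheral essential tori and higher genus boundary. For classifications based on two-ended splittings, see \cite{CM,DT,Ed}.

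Suppose that $\Gamma$ is planar and $G_\Gamma$ is one-ended. We complete $\Gamma$ to a triangulated sphere and cut along $4$--cycles, obtaining a finite tree $T(\Gamma)$ of pieces. A \emph{rigid} piece is a right-angled polyhedron in $\HH^3$, a \emph{hanging} piece is a polygon, and a \emph{fibered} piece is a product with a line. A \emph{move} between rigid pieces is a commensuration. A move between other pieces is a matching of their edges subject to explicit counting conditions. Each move determines finitely many linear maps between edge spaces. A \emph{bisimulation} is a finite set of moves in which each of these maps is continued by a move on the other side of the edge (Definition~\ref{def:bisim}). A few graphs, called \emph{geometric} (Definition~\ref{def:pieces}), are treated separately.

\begin{thm}\label{thm:main}
Let $\Gamma$ and $\Gamma'$ be planar graphs with one-ended groups.
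\begin{enumerate}
\item The graph $\Gamma$ is geometric if and only if $G_\Gamma$ is quasi-isometric to one of $\R^2$, $\R^3$, $\HH^2\times\R$, $F_2\times\Z$, $\HH^2$, $\HH^3$. The class can be read from $\Gamma$.
\item If neither graph is geometric, then $G_\Gamma$ and $G_{\Gamma'}$ are quasi-isometric if and only if there is a bisimulation between $T(\Gamma)$ and $T(\Gamma')$.
\end{enumerate}
\end{thm}

This settles the problem for all planar graphs. Indeed, splitting repeatedly along separating cliques decomposes any $G_\Gamma$ into finite and one-ended special subgroups. By Papasoglu--Whyte \cite{PW}, two such groups with infinitely many ends are quasi-isometric exactly when their one-ended factors represent the same set of quasi-isometry classes.

For non-geometric $\mathcal{CFS}$ graphs all pieces are fibered and all scales can be taken to be $1$. A bisimulation is then a color-preserving relation that respects adjacency, and we recover the classifications of \cite{NT,HNT}.

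\subsection{Deciding quasi-isometry}

Delete from $T(\Gamma)$ the hanging pieces and the edges joining two fibered pieces. A component containing a rigid piece is a \emph{cluster}. It is \emph{arithmetic} if each of its rigid pieces gives a non-uniform arithmetic lattice and none of its fibered pieces gives a virtually $\Z^2$ group. The clusters of a general planar graph are those of its one-ended factors.

\begin{thm}\label{thm:alg}
There is an algorithm that takes planar graphs $\Gamma,\Gamma'$ and decides whether $G_\Gamma$ and $G_{\Gamma'}$ are quasi-isometric, provided that one of the following holds:
\begin{enumerate}
\item $\Gamma$ has no arithmetic cluster;
\item both graphs are triangle-free, and $\Gamma$ does not contain $K_{2,3}$.
\end{enumerate}
For arbitrary planar graphs there is an algorithm that halts exactly when the groups are quasi-isometric.
\end{thm}

Case (1) includes every hyperbolic group with planar defining graph. Case (2) includes groups all of whose pieces are arithmetic, the situation that Behrstock--Neumann single out as the essential remaining one. There the pieces have infinitely many commensurations, and we bound the necessary ones using their actions on Bruhat--Tits trees.

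We do not obtain a decision procedure for all planar graphs. Theorem~\ref{thm:main} applies to the remaining pairs, but we have no computable bound on the size of a bisimulation for them.

\subsection{Overview}
Section~\ref{sec:prelim} lists the results we use. Section~\ref{sec:decomp} constructs the tree of pieces and proves that quasi-isometries preserve it. Theorem~\ref{thm:main} is proved in Sections~\ref{sec:decomp} and~\ref{sec:class}, and Theorem~\ref{thm:alg} in Sections~\ref{sec:alg} and~\ref{sec:arith}.

\section{Preliminaries}\label{sec:prelim}

The word ``uniformly'' refers to bounds that depend only on the groups and on the constants of the quasi-isometry in question.

\subsection{Splittings and relative hyperbolicity}

\begin{thm}[Caprace \cite{Cap}]\label{thm:caprace}
Let $\mathbb J$ be a family of induced subgraphs of $\Gamma$. Suppose that every induced $4$--cycle lies in a member, that distinct members meet in a possibly empty clique, and that each member contains every common neighbor of any two of its non-adjacent vertices. Then $G_\Gamma$ is hyperbolic relative to the groups $G_J$, $J\in\mathbb J$.
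\end{thm}

\begin{thm}[Mihalik--Tschantz \cite{MT}]\label{thm:MT}
If $G_\Gamma$ acts on a tree without inversions, then it is the fundamental group of a tree of special subgroups in which every vertex group fixes a vertex and every edge group fixes an edge.
\end{thm}

A subgroup of a relatively hyperbolic group is \emph{elementary} if it is virtually cyclic or conjugate into a peripheral subgroup. Consider the actions on trees with elementary edge groups and elliptic peripheral subgroups. A subgroup is \emph{universally elliptic} if it is elliptic in all of them. A \emph{JSJ tree} has universally elliptic edge groups, and its vertex groups are elliptic in every other tree with this property. All JSJ trees have the same tree of cylinders \cite{GL}.

\begin{thm}[\cite{BDM}, \cite{Groff}, {\cite[Theorem 1.1]{HH}}]\label{thm:HH}
Let $G,G'$ be one-ended groups, hyperbolic relative to subgroups that are not themselves relatively hyperbolic. A quasi-isometry $G\to G'$ sends peripheral cosets uniformly near peripheral cosets and extends to a quasi-isometry of cusped spaces. Its boundary map induces an isomorphism of the JSJ trees of cylinders that preserves vertex types and matches the limit sets of corresponding vertex groups.
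\end{thm}

\subsection{Geometric pieces}

\begin{thm}[Kapovich--Leeb \cite{KL}; see also \cite{KKL}]\label{thm:KL}
A quasi-isometry between universal covers of non-geometric graph manifolds sends Seifert pieces uniformly near Seifert pieces. A quasi-isometry between groups of the form $F_k\times\Z$, $k\ge2$, sends cosets of $\Z$ uniformly near cosets of $\Z$.
\end{thm}

\begin{thm}[Andreev; see \cite{DO}]\label{thm:andreev}
Consider a flag triangulation of the $2$--sphere with a set of pairwise non-adjacent marked vertices of valence four. Suppose that every induced $4$--cycle is the link of a marked vertex. Then the triangulation is dual to a unique finite-volume right-angled polyhedron in $\HH^3$, whose ideal vertices correspond to the marked vertices and whose faces correspond to the others.
\end{thm}

Let $P$ be such a polyhedron, with a possibly empty set of pairwise non-adjacent \emph{boundary faces}. Let $W$ be generated by the reflections in the other faces, and put $Y=W\cdot P$. Then $Y$ is the convex hull of the limit set of $W$, and is bounded by complete planes. The following statement is known; compare \cite{HLe}.

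\begin{thm}\label{thm:rigid}
Let $W,W'$ be as above and not uniform lattices. A quasi-isometry $W\to W'$ that uniformly preserves the cosets of cusp groups is uniformly close to the map induced by a unique isometry $g$ with $gY=Y'$. The groups $gWg^{-1}$ and $W'$ are commensurable. For fixed constants, $g$ lies in finitely many double cosets $W'gW$.
\end{thm}

\begin{proof}
The map extends to a quasi-isometry $Y\to Y'$ with uniform constants \cite[Theorem 1.2]{HeH}. If there are no boundary faces, Schwartz \cite{Sch} shows that its boundary map is that of a commensurating isometry. Otherwise the limit sets are complements of disjoint round discs and have measure zero. The boundary map is quasisymmetric, hence M\"obius by \cite[Theorem 1.1]{BKM}. In this case the stabilizer of $Y$ is discrete and contains $W$ with finite index, which gives commensurability and finiteness.

In both cases $g$ and the extension have the same boundary map, so they are uniformly close. In the lattice case $g$ therefore moves horoballs uniformly near horoballs. After multiplication by an element of $W'$ it moves a base point a bounded distance, and so sends three chosen cusps into a fixed finite set. This leaves finitely many possibilities.
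\end{proof}

\section{Graph decomposition}\label{sec:decomp}

From now on $\Gamma$ is planar and $G=G_\Gamma$ is one-ended. Thus $\Gamma$ is not complete and has no separating clique. Fix any embedding in the sphere. Every triangle bounds a face and every face is bounded by an induced cycle, since otherwise a clique would separate. Fill in the triangles and cone off the other faces. This gives a flag triangulation $\Delta$ of the sphere.

The vertices of $\Gamma$ are \emph{real}, and the cone points are \emph{boundary vertices}. No two boundary vertices are adjacent. We write $G_U$ for the subgroup generated by the real vertices of a complex $U$.

\subsection{The tree of pieces}

A \emph{square} is an induced $4$--cycle. Two squares \emph{cross} if one has vertices on both sides of the other. They then share a pair of opposite vertices, and the relation is symmetric. A \emph{cutting square} is a square of $\Delta$ crossed by no other.

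Cut $\Delta$ along all cutting squares, and cap each hole with the cone from a new \emph{cut vertex}. The resulting flag spheres are the \emph{pieces}. They are the vertices of a tree $T(\Gamma)$ whose edges are the cutting squares. Cut vertices have valence four and are pairwise non-adjacent. Decompositions of this kind appear in \cite{DO,HNT,NT}.

\begin{lem}\label{lem:pieces}
In a piece $Q$, either every square is the link of a cut vertex, or $Q$ is the suspension of a cycle. If opposite vertices $x,y$ of a cutting square $\sigma$ of $Q$ have a common neighbor strictly on the $Q$ side of $\sigma$, then $Q$ is a suspension with poles $x,y$.
\end{lem}

\begin{proof}
Let $\rho$ be a square of $Q$ that is not the link of a cut vertex. We claim that $\rho$ is crossed in $Q$. If it contains a cut vertex, the link of that vertex crosses it. Otherwise it is crossed by a square of $\Delta$. Any vertex of that square missing from $Q$ can be replaced by the cut vertex that hides it. This proves the claim.

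So, unless the first alternative holds, there are non-adjacent vertices $x,y$, neither a cut vertex, with common neighbors $w_1,\dots,w_k$ in $Q$, where $k\ge4$. The same is true in the situation of the second assertion. Take the $w_i$ in cyclic order.

Suppose that $w_1,w_2$ are not adjacent, and put $\rho=(x,w_1,y,w_2)$. A square crossing $\rho$ at $x,y$ needs a common neighbor between $w_1$ and $w_2$, and there is none. A square crossing it at $w_1,w_2$ must pass through both $w_3$ and $w_k$ on one side of $\rho$, which is impossible. By the claim, $\rho$ is the link of a cut vertex. That vertex is some $w_i$ and is the only vertex on its side of $\rho$, contradicting $k\ge4$. Hence the $w_i$ form a cycle, and $Q$ is its suspension because $Q$ is flag.
\end{proof}

\begin{defn}\label{def:pieces}
The graph $\Gamma$ is \emph{geometric} if $\Delta$ is a suspension, or if $\Delta$ has no squares and no boundary vertices. Assume that it is not geometric. A piece is
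\begin{itemize}
\item \emph{rigid} if all its squares are links of cut vertices;
\item \emph{hanging} if it is the suspension of a cycle of length at least five and some pole is a boundary vertex;
\item \emph{fibered} if it is the suspension of such a cycle and both poles are real;
\item \emph{degenerate} if it is an octahedron.
\end{itemize}
\end{defn}

Adjacent suspensions cannot have the same poles, because their common square would be crossed. A degenerate piece has one cut vertex, and either diagonal of its square can serve as its poles. Its neighbor is therefore rigid.

A cutting square $\sigma$ has one or two pairs of opposite real vertices. We call it \emph{linear} or \emph{flat} accordingly. Each such pair generates a copy of $D_\infty$ acting on its Cayley line. Let $E_\sigma$ be the product of these lines. Then $G_\sigma$ acts geometrically on $E_\sigma$, and its linear parts are all the sign changes. The observation on poles shows that hanging pieces are never adjacent, and that adjacent fibered pieces meet in a flat square.

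The group $G$ is the tree of groups with vertex groups $G_Q$ and edge groups $G_\sigma$. In its Bass--Serre tree, a degenerate vertex has valence one or two, according as the vertex opposite its cut vertex is a boundary vertex or is real. Delete those of valence one and erase those of valence two. Call the result $\cT$, and write $X_v,X_e$ for the cosets associated to its vertices and edges.

A cutting square of a non-degenerate piece is a \emph{free cusp} if its edge was deleted, and a \emph{port} otherwise. Each port $\sigma$ has an opposite port $\bar\sigma$. This is the same square in the adjacent piece, or $\sigma$ itself if that piece is degenerate. In either case $E_{\bar\sigma}=E_\sigma$.

\emph{Rigid pieces.} Theorem~\ref{thm:andreev} gives a polyhedron $P_Q$, whose boundary faces come from the boundary vertices. Put $Y_Q=G_Q\cdot P_Q$. The cusp groups are the groups $G_\sigma$. A horospherical section of $Y_Q$ is $E_\sigma$, or its product with an interval. For a flat square the two coordinate directions are orthogonal in the horosphere.

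\emph{Suspensions.} Let $Q$ be the suspension of the cycle $C$. Realize $C$ as the sides of a right-angled hyperbolic polygon. The translates of this polygon under $G_C$ form a planar surface $F_Q$, the \emph{base}.

If $Q$ is hanging, then $G_Q$ is $G_C$ or $G_C\times\Z/2$. The incident edges of $\cT$ correspond to the boundary lines of $F_Q$.

If $Q$ is fibered, then $G_Q=D_\infty\times G_C$, and the cosets of $D_\infty$ are the \emph{fibers}. Flat edges correspond to boundary lines of $F_Q$. Linear edges are parallel to the fibers, and we regard them as a discrete invariant set of marked points in $F_Q$. There are three cases.
\begin{itemize}
\item If $G_C$ is finite, $Q$ is a \emph{solid torus}. Here $F_Q$ is a right-angled polygon whose sides come alternately from cut vertices and boundary vertices. So there are at least three incident edges.
\item If $G_C$ is two-ended, $Q$ is a \emph{collar}. The real vertices of $C$ form a non-adjacent pair or a path of length two. As $C$ has length at least five, $Q$ has a linear port and at most one flat port. We identify the base coarsely with the Cayley line of the non-adjacent pair. Let $d_\sigma$ be the number of marked points of the port $\sigma$ per unit length.
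\item Otherwise $G_C$ is virtually free of rank at least two, and $Q$ is \emph{Seifert}. It is \emph{black} if $C$ contains a boundary vertex and \emph{white} if not. It is black exactly when some boundary line of $F_Q$ is \emph{free}, meaning that it does not come from a flat port.
\end{itemize}

\subsection{Quasi-isometry invariance}

A \emph{block} is a maximal union of collars and Seifert pieces that is connected in $T(\Gamma)$. A \emph{peripheral region} is a block, a degenerate piece with a flat square, or a flat square between two rigid pieces.

\begin{lem}\label{lem:periph}
If $\sigma$ bounds a peripheral region $Z$, then no vertex strictly beyond $\sigma$ is adjacent to two opposite real vertices of $\sigma$. The group $G$ is hyperbolic relative to the groups $G_Z$.
\end{lem}

\begin{proof}
If there were such a vertex, the piece beyond $\sigma$ would be a suspension with real poles, by Lemma~\ref{lem:pieces}. As this piece is not rigid, $Z$ is a block. The piece is then fibered and $\sigma$ is flat, so it belongs to $Z$. This is a contradiction.

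We check the hypotheses of Theorem~\ref{thm:caprace}. A square of $\Gamma$ lies in a piece. It is either a flat cutting square or lies in a collar or Seifert piece, so it lies in a peripheral region. The third hypothesis follows from the first assertion. Finally, suppose that two regions share non-adjacent real vertices. Both vertices then lie on the two distinct squares by which the regions face each other. One of these squares supplies a common neighbor strictly beyond the other, which is impossible.
\end{proof}

Collars are leaves of their block and do not enlarge its group. Gluing the spaces $F_Q\times\R$ shows that $G_Z$ is virtually $\Z^2$, virtually $F_k\times\Z$, or virtually a non-geometric graph manifold group, according as $Z$ has zero, one, or several Seifert pieces. None of these groups is relatively hyperbolic.

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
If $\Delta$ is a suspension, then $G$ is a polygon group times a group of order at most two, or the product of $D_\infty$ with a polygon group or an infinite virtually free group. This gives the first five classes. In the other geometric case, Theorem~\ref{thm:andreev} gives $\HH^3$.

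Suppose that $\Gamma$ is not geometric. By Lemma~\ref{lem:periph}, $G$ is either virtually a non-geometric graph manifold group or hyperbolic relative to proper subgroups. In both cases its divergence is superlinear, which excludes the first four classes. A group quasi-isometric to $\HH^2$ or $\HH^3$ is a virtual Poincar\'e duality group. By \cite[Theorem 10.9.2]{Davis}, $\Gamma$ would then be a cycle, a cone on a cycle, or the $1$--skeleton of a triangulated sphere. Hyperbolicity would exclude squares in $\Gamma$, so $\Gamma$ would be geometric.
\end{proof}

\begin{prop}\label{prop:inv}
Let $f\colon G\to G'$ be a quasi-isometry between the groups of non-geometric graphs. There is an isomorphism $\hat f\colon\cT\to\cT'$ such that $f$ sends each $X_v$ and $X_e$ uniformly near the corresponding coset. It preserves rigid pieces, hanging pieces, solid tori, collars, and Seifert pieces of each color. Moreover, $f$ uniformly preserves fibers and free cusps.
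\end{prop}

\begin{proof}
\emph{Step 1: the JSJ tree.} Form $\bar\cT$ from $\cT$ by collapsing the lifts of blocks and subdividing every edge whose ends are both rigid or hanging. This tree is bipartite, with the rigid and hanging vertices on one side and elementary vertices on the other. Distinct edge groups at a rigid or hanging vertex have finite intersection. Hence $\bar\cT$ is its own tree of cylinders. We show that it is a JSJ tree.

Suppose that an induced subgraph $\Omega$ with $G_\Omega$ elementary separates two vertices $s,t$ of $\Gamma$. Together with the boundary vertices, it separates them in $\Delta$. A minimal separator in a triangulated sphere spans an induced cycle. So $s,t$ are separated by an induced cycle $\gamma$, of length at least four, whose real vertices lie in $\Omega$. There are two cases.

If $G_\Omega$ is conjugate into $G_Z$, then $\Omega\subset Z$, as one sees in the abelianization. A vertex of $\gamma$ outside $Z$ would be a boundary vertex whose two neighbors on $\gamma$ are non-adjacent real vertices of $Z$. Lemma~\ref{lem:periph} excludes this. So $\gamma$ lies in $Z$, and it separates no two vertices of a rigid or hanging piece.

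If $G_\Omega$ is virtually cyclic, then $\Omega$ has at most one non-adjacent pair. This forces $\gamma$ to be a square. It therefore separates no two vertices of a cutting square or of a rigid piece.

By Theorem~\ref{thm:MT}, the rigid vertex groups and the edge groups of $\bar\cT$ are universally elliptic. So are its elementary vertex groups, which are peripheral or contain an edge group with finite index.

Suppose finally that $s,t$ lie in a hanging piece with poles $a,b$. Then $\gamma=(a,x,b,y)$ with $x,y\in\Omega$. The square $(a,s,b,t)$ gives a splitting over a two-ended group, relative to the peripheral subgroups, in which $xy$ is hyperbolic. So $G_\Omega$ is not universally elliptic. By Theorem~\ref{thm:MT} again, hanging groups are elliptic in every tree with universally elliptic edge groups. Thus $\bar\cT$ is a JSJ tree.

\emph{Step 2: cosets.} Theorem~\ref{thm:HH} gives an isomorphism $\bar\cT\to\bar\cT'$ and shows that peripheral cosets are uniformly preserved. If $G$ is a single block, then so is $G'$, and there is nothing to prove in this step.

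The remaining vertex groups are relatively quasiconvex \cite{HH}. So each of their cosets is uniformly near the intersection of the Cayley graph with the union of the geodesics joining points of its limit set. These cosets are therefore uniformly preserved. So are the edge cosets, which are coarse intersections of adjacent vertex cosets. Free cusps are preserved because they give the peripheral cosets that are not vertices.

Relative to its edge groups, a hanging group has a circle as boundary. The boundary of a rigid group relative to its cusp groups is not a circle. So these two kinds are preserved. Solid tori are the two-ended vertices of valence at least three. Blocks are the peripheral vertices of infinite valence.

\emph{Step 3: blocks.} By Theorem~\ref{thm:KL}, $f$ uniformly preserves the Seifert pieces of each block and their fibers. Each linear edge at a block is parallel to the fibers of exactly one vertex of that block. A collar is uniformly near the union of the linear edges in one parallel class. The classes that arise in this way are exactly those not parallel to a Seifert fiber. Hence collars and their fibers are preserved too.

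Two vertices of a block are adjacent exactly when their coarse intersection is a flat. A flat edge leaving the block lies in a finite neighborhood of exactly one of its vertex spaces. This defines $\hat f$ on all of $\cT$.

For a Seifert piece, identify the two ends of each boundary line that comes from a flat port. The resulting quotient of the space of ends of the base is a circle if the piece is white. If it is black, an arc joining two free lines disconnects the quotient. Thus colors are preserved.
\end{proof}

\section{Quasi-isometric classification}\label{sec:class}

Let $\Gamma,\Gamma'$ be non-geometric. A \emph{state} is a triple $s=(\sigma,\sigma',A)$, where $\sigma,\sigma'$ are ports of the two graphs and $A\colon E_\sigma\to E_{\sigma'}$ is a linear isomorphism, taken up to sign changes on both sides. Its \emph{reverse} is $\bar s=(\bar\sigma,\bar\sigma',A)$. An affine map between edge spaces of $\cT$ and $\cT'$ determines a state.

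\begin{defn}\label{def:move}
A \emph{move} goes from a piece $Q$ of $\Gamma$ to a piece $Q'$ of $\Gamma'$ of the same kind. It has a finite set of states, its \emph{exits}, in which all ports of $Q$ and $Q'$, and no others, occur.
\begin{enumerate}
\item For rigid pieces, a move is an isometry $g$ such that $gG_Qg^{-1}$ is commensurable with $G_{Q'}$ and $g$ maps the set of free cusps onto the set of free cusps. Its exits are the states of the maps that it induces on horospheres at the other cusps. There are finitely many, because a finite-index subgroup has finitely many cusp orbits.
\item For hanging pieces, a move is any set of exits as above.
\item For fibered pieces, a move is a set of exits as above, together with a number $\lambda>0$. Every exit multiplies the fiber coordinate by $\lambda$. A flat exit is diagonal in the fiber and transverse coordinates. In addition:
\begin{enumerate}
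\item Seifert pieces must have the same color.
\item For solid tori, there must be a bijection between the incident edges in $\cT$ and $\cT'$ whose pairs of ports are exactly those of the exits.
\item For collars, put $\mu=\sum d_\sigma/\sum d_{\sigma'}$. A flat exit must multiply the transverse coordinate by $\mu$. The linear exits must admit weights $n_s\ge0$ such that, for all linear ports,
\[
\sum_{s=(\sigma,\cdot,\cdot)}n_s=d_\sigma,\qquad \sum_{s=(\cdot,\sigma',\cdot)}n_s=\mu d_{\sigma'}.
\]
\end{enumerate}
\end{enumerate}
\end{defn}

\begin{defn}\label{def:bisim}
A \emph{bisimulation} is a finite nonempty set of moves such that the reverse of each exit of each move is an exit of some move in the set.
\end{defn}

The linear maps play the role of the edge labels of \cite{BN2} and the stretch factors of \cite{CM}. Density conditions related to the one for collars occur in \cite{Ed,HLu}.

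\subsection{Realizing moves}

The next lemma is a variant of the fattened tree theorem of \cite{BN1}; see also \cite{CM}. A \emph{line} of the trivalent planar tree is the boundary of a complementary region.

\begin{lem}\label{lem:tree}
Let $F,F'$ be trivalent planar trees. Color the lines of each with finitely many colors, invariantly under a cocompact group. Let $\mathcal R$ be a finite set of triples $(c,c',t)$, with $t>0$, in which all colors of both trees occur. Then there is a quasi-isometry $F\to F'$ inducing a bijection of lines with the following property. On each line it is within a fixed distance of an affine map whose colors and absolute slope form a triple of $\mathcal R$. Any prescribed triple can be made to occur.
\end{lem}

\begin{proof}
Choose $r$ such that every half-tree contains a line of each color within distance $r$ of its root. Put $D=2r+3$. Suppose that lines $n,n^+$ share an edge, and choose one of the two half-trees between them. We can \emph{insert} in it lines with any prescribed sequence of $k$ colors: go $k$ steps out along $n$, and pick one line from each branch on the way back. Consecutive lines in the resulting chain from $n$ to $n^+$ are at distance at most $D$.

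Start with a pair of lines and an affine map realizing the prescribed triple. A \emph{front} is a bi-infinite geodesic with a chosen side. It is either an initial line, or consists of rays of two matched lines joined by a segment of length at most $D$. Suppose we have fronts $\gamma,\gamma'$ and a map $\psi\colon\gamma\to\gamma'$ that is boundedly close to the chosen affine maps on the rays.

The lines on the chosen side that share an edge with $\gamma$ form a sequence $(n_i)_{i\in\Z}$. Consecutive terms share an edge, and each term meets $\gamma$ in at most $D+2$ edges. Define $(n'_j)$ in the same way. Merge the two sequences according to position, using $\psi$. Only boundedly many consecutive terms come from the same sequence. By insertion, give every $n'_j$ a partner in $F$ and every $n_i$ a partner in $F'$, in the merged order and with colors allowed by $\mathcal R$.

We obtain matched sequences $(m_k)$ and $(m'_k)$, at bounded distance from the fronts. Choose the affine map $m_k\to m'_k$ to have an allowed slope, to respect the planar orientations, and to match points nearest to the fronts. Each pair $m_k,m_{k+1}$ and its partner now define a new pair of fronts. All the bounds depend only on $D$ and $\mathcal R$, since each affine map is normalized afresh.

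At each step, the distance from an unmatched line to the front facing it decreases. So every line is eventually matched. Let two lines share an edge $x$ not on the initial line, and let $\gamma$ be the last front with $x$ strictly on its chosen side. Both lines are matched at $\gamma$ or at the new fronts that it produces. If $x$ lies on a ray of a new front, the later affine map was chosen close to the earlier one there. Otherwise $x$ is at bounded distance from $\gamma$, and both maps send it near the $\psi$--image of its projection. The same conclusion holds by construction on the initial line.

Thus the affine maps combine to a coarsely Lipschitz map. By symmetry, so do their inverses.
\end{proof}

\begin{lem}\label{lem:realize}
Let $s$ be an exit of a move from $Q$ to $Q'$. There is a quasi-isometry $G_Q\to G_{Q'}$ that induces a bijection of incident edges and is within a fixed distance of an affine map on each of them. The states of these affine maps are exits of the move, and $s$ is among them.
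\end{lem}

\begin{proof}
For a rigid move, use the commensuration.

Suppose that the pieces are hanging or Seifert. Pass to free subgroups of finite index in the base groups, and choose trivalent spines of the quotient surfaces. This identifies the bases coarsely with trivalent planar trees. Color the lines by their orbits. On each line, edge count and the coordinate from $E_\sigma$ differ by an affine map up to bounded error. Lemma~\ref{lem:tree} therefore gives a quasi-isometry $\phi$ of bases with the slopes prescribed by the exits. For black pieces we match free lines with free lines. This finishes the hanging case.

For Seifert pieces we must also match the marked points. Split the points of each port into coarsely dense subsets, one for each exit containing that port. A quasi-isometry between non-amenable uniformly discrete spaces of bounded geometry is at bounded distance from a bijection \cite{Wh}. So corresponding subsets can be matched at bounded distance from $\phi$.

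For solid tori, use the given bijection. For collars, let $\phi$ be multiplication by $\mu$. Split the marked points into subsets with densities $n_s$ in the source and $n_s/\mu$ in the target, with bounded discrepancy. If $n_s=0$, use one point on each side. Matching corresponding subsets in order gives a bijection at bounded distance from $\phi$.

In each fibered case, take the product of the base map with multiplication by $\lambda$ on the fibers.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}(2)}

Suppose that there is a bisimulation. A move without exits is a commensuration of the whole groups, so assume that there are exits. For every move and exit, fix a map given by Lemma~\ref{lem:realize}. Use one of them at a pair of base vertices, and proceed outward in the trees.

Suppose that the map on $X_v$ is close on $X_e$ to an affine map $\alpha\colon X_e\to X_{e'}$ with state $s$. Let $w,w'$ be the next vertices. Choose a move with exit $\bar s$, and take the fixed map for that exit. After composing with left multiplications, it sends $X_w$ to $X_{w'}$ and $e$ to $e'$. The edge groups contain all sign changes and cocompact groups of translations. So we can also arrange that it is within a fixed distance of $\alpha$ on $X_e$.

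This gives an isomorphism of trees and a quasi-isometry on each vertex space. Up to isometries only finitely many maps are used, so all constants are bounded. The maps agree up to bounded error on edge spaces. Each group element lies in the vertex spaces of a subtree of bounded size, and each edge of the Cayley graph lies in a vertex space or joins the two sides of an edge space. So the maps combine to a coarsely Lipschitz map $G\to G'$. Their coarse inverses do the same, and the groups are quasi-isometric.

Conversely, let $f\colon G\to G'$ be a quasi-isometry, and apply Proposition~\ref{prop:inv}. At each rigid vertex $v$, Theorem~\ref{thm:rigid} gives a move $g_v$. These moves lie in finitely many double cosets and so have finitely many exits in total.

At a collar, $f$ induces a quasi-isometry $\phi$ of base lines and a bijection of their marked points. Up to bounded error, $\phi$ sends an interval to the interval between the images of its ends. Counting marked points shows that $\phi$ is at bounded distance from an affine map of slope $\pm\mu$. Subsequential limits of the frequencies of pairs of ports give weights as in Definition~\ref{def:move}.

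Let $v$ be fibered. If it is adjacent to a rigid vertex or a collar, then $f$ is close to an affine map on some fiber of $v$. Let $\lambda_v$ be its absolute slope. This does not depend on the choices, because any two fibers are at finite distance. For the other fibered vertices, put $\lambda_v=1$.

Now assign a state to each edge of $\cT$.
\begin{itemize}
\item If the edge has a rigid end $v$, use the exit of $g_v$. When both ends are rigid, the two linear maps agree because both are determined by $f$.
\item If it joins fibered vertices $v,w$, use the diagonal map with entries $\lambda_v,\lambda_w$.
\item If it joins a fibered vertex $v$ to a hanging vertex, use $\lambda_v$.
\end{itemize}
On a flat edge between a rigid and a fibered vertex, the map is a similarity of horospheres preserving the fiber direction, so it is diagonal. On a flat edge at a collar, the transverse factor is $\mu$ by construction. Hence the states at each hanging or fibered vertex form a move. Only finitely many states occur, so these moves and representatives of the $g_v$ form a bisimulation. \qed

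\section{Deciding quasi-isometry}\label{sec:alg}

The \emph{degree} of a rigid move $g$ is the larger of the indices of $gG_Qg^{-1}\cap G_{Q'}$ in its two factors.

\begin{lem}\label{lem:search}
For each $n$ one can carry out a finite search for a bisimulation. The search succeeds if there is a quasi-isometry whose moves $g_v$ all have degree at most $n$. It also succeeds if there is a bisimulation consisting of rigid moves of degree at most $n$.
\end{lem}

\begin{proof}
The polyhedra are determined by polynomial equations and inequalities, so they can be computed with algebraic coordinates. We first list the rigid moves of degree at most $n$, up to double cosets.

Fix a loxodromic $a\in G_Q$ and a point on its axis. For such a move $g$, the group $L=G_Q\cap g^{-1}G_{Q'}g$ belongs to a computable finite list and contains $a^{n!}$. The image of the axis projects to a closed geodesic of known length, which cannot stay in a cusp. After multiplying $g$ by an element of $G_{Q'}$, the image of the chosen point therefore lies in a computable ball. So $g$ conjugates generators of $L$ into a computable finite subset of $G_{Q'}$. These images determine $g$, which is found by solving polynomial equations. Membership in the reflection groups is decidable, so we can test the degree, test the condition on free cusps, and compute the exits.

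In the bisimulation constructed from a quasi-isometry in Section~\ref{sec:class}, the exits of the other moves are diagonal. Their entries are $1$, the numbers $\mu$ of pairs of collars, or entries of rigid exits. This leaves finitely many states, and hence finitely many possible moves. The conditions of Definition~\ref{def:move} are finite checks or systems of linear inequalities. Finally, test every set of these moves.
\end{proof}

Running the search for $n=1,2,\dots$ proves the last assertion of Theorem~\ref{thm:alg} for non-geometric graphs. Theorem~\ref{thm:main}(1) and the reduction to one-ended factors give the general statement. They likewise reduce (1) and (2) to non-geometric graphs.

Let $v$ be a rigid vertex over $Q$. Write $H_Q$ for the group of isometries $g_v$ induced by the self-quasi-isometries of $G$ that fix $v$. It contains $G_Q$. The next lemma extends an argument of \cite{BN2}.

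\begin{lem}\label{lem:discrete}
If $H_Q$ is not discrete, then the cluster of $Q$ is arithmetic.
\end{lem}

\begin{proof}
The commensurator of $G_Q$ is not discrete. So $P_Q$ has no boundary faces, and $G_Q$ is arithmetic by Margulis's criterion. Let $e$ be an edge from $v$ to $w$, with cusp $\xi$.

Some element of $H_Q$ fixes $\xi$ and scales its horospheres by a factor $t\ne1$. Otherwise the $H_Q$--orbit of a small horoball at $\xi$ would be an infinite family of disjoint horoballs, since it comprises finitely many $G_Q$--orbits. This would make $H_Q$ discrete. Let $f$ be a quasi-isometry inducing that element. It fixes $e$ and $w$.

If $w$ is rigid, its group $H$ contains a loxodromic fixing a parabolic point, so it is not discrete. The vertex $w$ is not a collar, because a move from a collar to itself has $\mu=1$. It is not hanging or a solid torus, because $e$ is flat.

If $w$ is Seifert, then $f$ scales its fibers by $t$. Let $e_1$ join $w$ to another rigid vertex. There are $i<j$ and $\gamma$ in the stabilizer of $w$ in $G$ such that $\gamma\hat f^je_1=\hat f^ie_1$. Then $f^{-i}\gamma f^j$ fixes $e_1$ and scales the fibers by $t^{j-i}\ne1$. So the group $H$ of that rigid vertex is not discrete either. The conclusion now spreads through the cluster.
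\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}(1)]
By Lemma~\ref{lem:discrete}, every $H_Q$ is discrete. Adjoining the reflections in the boundary planes of $Y_Q$ gives a lattice. Hence $Y_Q/H_Q$ has volume at least $v_0$, a universal positive lower bound for volumes of hyperbolic $3$--orbifolds.

If $g$ is induced by a quasi-isometry $G\to G'$, then both $G_Q$ and $g^{-1}G_{Q'}g$ lie in $H_Q$. So the degree of $g$ is at most $\max(\operatorname{vol}P_Q,\operatorname{vol}P_{Q'})/v_0$. Apply Lemma~\ref{lem:search}.
\end{proof}

\section{Groups with arithmetic pieces}\label{sec:arith}

We now prove Theorem~\ref{thm:alg}(2). By case (1), we may assume that $\Gamma$ has an arithmetic cluster. A Seifert piece would contain $K_{2,3}$. So every non-degenerate piece of $\Gamma$ is rigid and arithmetic. We may assume the same for $\Gamma'$, since this is necessary for quasi-isometry and is decidable by Vinberg's criterion \cite{MR}.

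As there are no triangles, all the polyhedra are ideal and no port is opposite to itself. If there are no ports, quasi-isometry is commensurability, which is decided by the invariant trace fields \cite{MR}. So assume that each graph has at least two rigid pieces.

It suffices to compute $n$ such that quasi-isometric groups admit a bisimulation of degree at most $n$. We assume from now on that the groups are quasi-isometric. Let $\cH$ be the set of moves induced by quasi-isometries $G\to G'$, and call their exits \emph{good}. The reverse of a good state is good. Also $gH_Q\subset\cH$ and $gH_Qg^{-1}=H_{Q'}$ for $g\in\cH$ from $Q$ to $Q'$.

\subsection{Congruence properties}

All vertices of $P_Q$ have valence four, so it has a triangular face $F$. Place the vertices of $F$ at $0,1,\infty$. The commensurator of $G_Q$ is then generated by $\PGL_2(K)$ and complex conjugation $c$, for some $K=\Q(\sqrt{-d})$ with ring of integers $\cO$. After composing with a reflection, every move lies in $\PGL_2(K)$. Let $\Lambda$ be the preimage in $\SL_2(\cO)$ of $G_Q\cap\PSL_2(\cO)$.

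For a prime $\fp$ of $K$, let $\mathcal X_\fp$ be the Bruhat--Tits tree, with standard vertex $o$. Put $D_\fp(g)=d(o,g^{-1}o)$. For a cusp $\xi$, let $b_\fp(g,\xi)$ be the Busemann difference of $o$ and $g^{-1}o$ at $\xi$. This is the valuation by which $g$ rescales the integral unipotents fixing $\xi$. It is $\fp$--adically locally constant and takes exactly the values $D_\fp,D_\fp-2,\dots,-D_\fp$. The degree of $g$ is bounded by a computable function of $\prod N\fp^{D_\fp(g)}$.

The next lemma uses a face with few sides. Such faces are also central to the recent classification of arithmetic ideal right-angled polyhedra \cite{ADFKW}, which we do not need.

\begin{lem}\label{lem:level}
For odd $\fp$, the orientation-preserving subgroup of $G_Q$ fixes $o$, and $\Lambda$ fixes no other point of $\mathcal X_\fp$. There is a computable power $m$ of $2$ such that the adelic closure of $\Lambda$ contains the principal congruence subgroup of level $m$.
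\end{lem}

\begin{proof}
The closure of a cyclic unipotent group contains its component at each rational prime. Let $p$ be odd and put $R=\cO\otimes\Z_p$. The faces adjacent to $F$ give the elementary matrices with entry $2$ in $\Lambda$. So the closure contains $\SL_2(\Z_p)$. This group fixes only $o$ in $\mathcal X_\fp$ for $\fp\mid p$. Since an arithmetic group has bounded orbits in the tree, the first assertion follows.

Suppose that the closure does not contain $\SL_2(R)$. Color the faces in checkerboard fashion with $F$ black. We claim that the reflection in every black face is congruent to $c$ modulo $p$.

Suppose this holds for a black face $B$, and let $B_1$ be a black face sharing a vertex with it. The product of their reflections is a unipotent $u=1+N$, and it is inverted by the reflection in $B$. So $N\equiv\sqrt{-d}\,N_0$ modulo $p$, with $N_0\in\mathfrak{sl}_2(\mathbb F_p)$.

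If $N_0\ne0$, its conjugates span $\mathfrak{sl}_2(\mathbb F_p)$. Then $u$ and $\SL_2(\Z_p)$ generate $\SL_2(R/p)$. Indeed, for $p\nmid d$ they give all elementary matrices, and for $p\mid d$ they give the kernel of reduction to $\SL_2(\mathbb F_p)$. The elements $u^{p^k}=1+p^kN$ similarly give all the higher congruence quotients. This contradicts our assumption. So $N\equiv0$, and the claim follows by connectedness.

The white faces are the vertices of a simple planar graph whose edges are the vertices of $P_Q$. Hence some white face has at most five sides. Consider one of its sides. Change coordinates so that this side is $(0,\infty)$ and its neighbors are $(0,1)$ and $(y,\infty)$, where $y\ge1$. The two black unipotents $1+N$ and $1+N'$ at its ends satisfy $\operatorname{tr}(NN')=\pm4y$. So $4y$ is an integer divisible by $p^2$. Let $y_1,y_2,\dots$ be these numbers for the successive sides. Computing cross-ratios gives the following.
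\begin{itemize}
\item For a triangle, $y_1=1$.
\item For a quadrilateral, $(y_1-1)(y_2-1)=1$, so $4y_1\in\{5,6,8,12,20\}$.
\item For a pentagon, $(y_1-1)(y_2-1)=y_4$, which reads $1\equiv0$ modulo $p$.
\end{itemize}
Each case is impossible. So the closure contains $\SL_2(R)$ for all odd $p$.

Finally, the cusps $0$ and $\infty$ give a computable $k$ such that $\Lambda$ contains the elementary matrices with entries in $k\cO$. Their $2$--adic closure contains the congruence subgroup of level $k^2$.
\end{proof}

Choose one $m$ for all pieces. Let $S$ be the set of rational primes $p$ such that the orientation-preserving subgroup of $H_Q$ is unbounded in $\mathcal X_\fp$ for some $\fp\mid p$. As $c\in H_Q$, it is then unbounded for every $\fp\mid p$.

\begin{lem}\label{lem:S}
The set $S$ does not depend on the piece, and $2\notin S$. If $S\ne\varnothing$, then $H_Q$ contains every element of $\SL_2(K)$ that is integral outside $S$ and congruent to $1$ modulo $m$. If a prime of $S$ splits in the field of some piece, then all pieces have the same field, and the two conformal structures on each $E_\sigma$ agree.
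\end{lem}

\begin{proof}
Let $H$ be the preimage of $H_Q\cap\PSL_2(K)$ in $\SL_2(K)$. Its adelic closure $\bar H$ is open. Let $\fp$ lie over $S$. The fixed set of $\Lambda$ in $\mathcal X_\fp$ is bounded, so some $H_Q$--conjugate of $\Lambda$ has a disjoint fixed set. The projection of $\bar H$ to $\SL_2(K_\fp)$ is therefore open and unbounded. By a theorem of Tits \cite{Pr} it is the whole group. The intersection of $\bar H$ with this factor is open and normal, so $\bar H$ contains the factor.

The group $H$ is dense in $\bar H$ and contains $\Lambda$. Hence it has finite index in $\bar H\cap\SL_2(K)$. For every finite nonempty $S_0\subset S$, it therefore meets $\SL_2(\cO[1/S_0])$ in a subgroup of finite index. Serre \cite{Se} proved that every such subgroup is a congruence subgroup. By Lemma~\ref{lem:level}, it contains the subgroup of level $m$, and it is the whole group if $2\in S_0$.

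In particular, for $p\in S$ and any cusp, some element of $H_Q$ fixes that cusp and has derivative a nontrivial power of $p$. At a port, the corresponding quasi-isometry also fixes the neighboring vertex. So $p$ belongs to the set $S$ of the neighbor. Thus $S$ is constant on each tree, and conjugation by $\cH$ shows that it is the same for both.

If an odd $p\in S$ splits, we can instead take the derivative to generate a nontrivial power of $\fp$. This linear map has non-real eigenvalues. It preserves just one conformal structure, and its eigenvalues generate $K$. The last assertion follows along the tree.

Suppose that $2\in S$. Choose a piece with only one port, at the vertex $\xi$; such a piece exists because the tree is finite. The half-turn about an edge of its polyhedron fixes $o$ at all odd primes. So $\cO[1/2]^2$ is the direct sum of its intersections with the two eigenlines. Adjacent vertices therefore have inverse ideal classes over $\cO[1/2]$. A neighbor of a neighbor of $\xi$ has the same class as $\xi$, and so is equivalent to it under $\SL_2(\cO[1/2])$. Thus $H_Q$ sends $\xi$ to a free cusp, contradicting Proposition~\ref{prop:inv}.
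\end{proof}

For $\fp$ not over $S$, a move $g\in\cH$ sends a fixed point of the orientation-preserving subgroup of $H_Q$ to one of the corresponding subgroup of $H_{Q'}$. The fixed points of $\Lambda$ lie within $v_\fp(m)$ of $o$. Hence
\begin{equation}\label{eq:bounded}
D_\fp(g)\le2v_\fp(m)\qquad\text{for $\fp$ not over $S$.}
\end{equation}
If $S$ is empty, this bounds the degree. We assume from now on that $S\ne\varnothing$.

\subsection{Preservation of scale}

Fix an odd prime $p$. At a port $\sigma$, the rational translations of $E_\sigma$ are the rational unipotents fixing the cusp. The $p$--integral ones span a $\Z_p$--lattice $L_\sigma$. For a state $s=(\sigma,\sigma',A)$ with $A$ rational, let $\beta(s)$ be the $p$--adic valuation of $\det A$ in bases of $L_\sigma$ and $L_{\sigma'}$. For the exit of $g$ at $\xi$ we have
\[
\beta(s)=\sum_{\fp\mid p}(\deg\fp)\,b_\fp(g,\xi),
\]
where $\deg\fp$ is the residue degree.

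The lattices $L_\sigma$ and $L_{\bar\sigma}$ may differ. Let $\kappa(\sigma)$ be the valuation of their relative covolume, with its sign chosen so that
\[
\delta(s):=\beta(\bar s)-\beta(s)=\kappa(\sigma')-\kappa(\sigma).
\]

\begin{lem}\label{lem:offset}
Every good state has $\delta=0$.
\end{lem}

\begin{proof}
A good state is an exit of some bisimulation. Suppose that this bisimulation has exits with $\delta\ne0$. Choose one of them with $|\beta|$ maximal, say the exit of $g$ at $\xi$. Let $t$ be its value of $\beta$. We treat $t\ge0$; the other case is the same with signs reversed.

At each cusp, choose the horosphere on which the integral unipotents have covolume one. Suppose that a set of cusps is invariant under a torsion-free subgroup of finite index in $\Lambda$. Its \emph{mass} is the total area of the corresponding cusp tori, divided by the volume of the quotient manifold. Mass is independent of the subgroup and is $\Lambda$--invariant. The map $g$ multiplies mass by a constant on any such set where all the functions $b_\fq(g,\cdot)$ are constant.

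Choose a compact open neighborhood $O\times O'$ of $\xi$ on which all these functions are constant. Here $O$ is a ball in $\prod_{\fp\mid p}\mathbb P^1(K_\fp)$, and $O'$ involves finitely many other primes. Choose a ball $O^-$ on which the functions $b_\fp$, $\fp\mid p$, take the opposite values. So $\beta=t$ on $O\times O'$ and $\beta=-t$ on $O^-\times O'$.

By Lemma~\ref{lem:level}, the stabilizer of $O'$ in $\Lambda$ is transitive on the $p$--adic balls of each radius. Therefore the mean of $\kappa$ over the non-free cusps in $B\times O'$ is the same for all nonempty compact open sets $B$. The same holds in the target, with $gO'$ in place of $O'$. It follows that $\delta$ has the same mean $M$ on $O\times O'$ and on $O^-\times O'$.

If $M\ge0$, some exit $s_1$ in $O\times O'$ has $\delta>0$, because $\delta$ is not identically zero there. Then $\beta(\bar s_1)>t$. If $M<0$, some exit $s_1$ in $O^-\times O'$ has $\delta<0$, and then $\beta(\bar s_1)<-t$. In both cases $\bar s_1$ is an exit with $\delta\ne0$, contradicting maximality.
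\end{proof}

\subsection{Bounding the degree}

Let $m_1$ be the product of $m$ and the absolute discriminants of all the fields. Compute a finite set $\Pi$ of odd primes containing
\begin{itemize}
\item all odd primes that ramify in one of the fields;
\item a prime from each invertible residue class modulo $m_1$;
\item for each field and each ray class modulo $m$, a prime lying under a prime ideal in that class.
\end{itemize}
This set does not depend on $S$. We show that there is a bisimulation whose moves satisfy $D_\fp\le2v_\fp(m)$ over $2$, and
\begin{equation}\label{eq:target}
(\deg\fp)D_\fp\le2\ \text{ over }\Pi,\qquad D_\fp=0\ \text{ at all other odd primes.}
\end{equation}
These conditions give a computable bound on the degree, and so complete the proof of Theorem~\ref{thm:alg}(2).

There are two cases. In the \emph{split case}, a prime of $S$ splits in one of the fields. Let $S^+$ consist of $S$ and those primes of $\Pi$ that lie under an ideal in the ray class of a prime over $S$. Let $\Theta$ be the group of $S^+$--units of $K$ congruent to $1$ modulo $m$.

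In the \emph{non-split case}, let $S^+$ consist of $S$ and those primes of $\Pi$ congruent modulo $m_1$ to a prime of $S$. No prime of $S^+$ then splits in any of the fields, and the added primes are inert. Let $\Theta$ be the group of rational $S^+$--units congruent to $1$ modulo $m$.

In both cases $\Theta$ acts on each $E_\sigma$ by scalar multiplication. By Lemma~\ref{lem:S}, the two sides of an edge give the same set of transformations. So the class of $\Theta$--multiples of good states is closed under reversal. All its members have $\delta=0$.

Let $J_Q$ be the group of $k\in\GL_2(K)$ that are congruent to $1$ modulo $m$, lie in $\GL_2(\cO_\fq)$ outside $S^+$, and have $\det k\in\Theta$.

\emph{Claim. The maps $gk$, with $g\in\cH$ orientation preserving and $k\in J_Q$, are moves. Their exits are exactly the $\Theta$--multiples of good states.}

Let $x\in K^2$ span a cusp $\zeta$. The ideals generated by the coordinates of $x$ and of $kx$ agree outside $S^+$. By the definition of $S^+$, there is $\theta\in\Theta$ such that the ideals of $x$ and $\theta kx$ agree outside $S$.

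At every finite place there is now a determinant-one matrix taking $x$ to $\theta kx$. It can be chosen integral outside $S$ and congruent to $1$ modulo $m$. The solutions of $hx=\theta kx$ in $\SL_2$ form a coset of a one-dimensional unipotent group. Strong approximation gives a rational solution $h$ satisfying the same conditions, and $h\in H_Q$ by Lemma~\ref{lem:S}.

The element $h^{-1}k$ fixes $\zeta$ with derivative $(\theta^2\det k)^{\pm1}\in\Theta$. So $gk$ respects free cusps, and its exit at $\zeta$ is a $\Theta$--multiple of the exit of $gh\in\cH$. Conversely, split $\cO^2$ as the sum of its intersection with $\zeta$ and a complement. The elements $\theta\oplus1$ of $J_Q$ realize every derivative in $\Theta$. This proves the claim.

The group $J_Q$ fixes the balls of radius $v_\fp(m)$ about $o$ for $\fp\mid2$, and fixes $o$ at odd primes outside $S^+$. So the maps $gk$ satisfy \eqref{eq:bounded} at all primes outside $S^+$. Let $\mathcal B$ be the set of those that also satisfy \eqref{eq:target}. It meets only finitely many double cosets. We show that representatives of these form a bisimulation.

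First, $\mathcal B$ is nonempty. Take $g\in\cH$. The parity of $D_\fp(g)$ is that of $v_\fp(\det g)$. Suppose it is odd at a prime $\fp$ over $S$ but not over $\Pi$. There is an element of $\Theta$ generating $\fp'\fp^{-1}$ for some $\fp'$ over $\Pi$. Multiply $g$ by an element of $J_Q$ with this determinant. After finitely many such steps, $D_\fp$ is even at every odd prime outside $\Pi$. Strong approximation for $\SL_2$ then gives a further element of $J_Q$ that reduces each $D_\fp$ over $S^+$ to $0$ or $1$. The resulting move lies in $\mathcal B$.

Next, let $s$ be an exit of a move in $\mathcal B$. By the claim, $\bar s$ is the exit of some $gk$ at a cusp $\zeta$. Multiplying $k$ by a unipotent of $J_Q$ fixing $\zeta$ does not change this exit. For $\fp$ over $S^+$, the local unipotent group is transitive on each horosphere of $\mathcal X_\fp$ centered at $\zeta$. By strong approximation we may therefore arrange that
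\[
D_\fp(gk)=|b_\fp(gk,\zeta)|\qquad\text{for all $\fp$ over $S^+$.}
\]

It remains to compare these Busemann values with those of $s$. If $p\in S^+$ does not split, then $(\deg\fp)b_\fp=\beta$ on each side, and $\beta(\bar s)=\beta(s)$ by Lemma~\ref{lem:offset}.

If $p$ splits, we are in the split case. The lattices $L_\sigma$ and $L_{\bar\sigma}$ are then rank-one $\cO\otimes\Z_p$--modules in the same space, and both are invariant under the sign changes. So they differ by a power of $p$. The equation $\delta=0$ says that this power is the same in the source and the target. Hence $s$ and $\bar s$ have the same values $b_\fp$, up to exchanging $\fp$ and $\bar\fp$.

In either case the bounds \eqref{eq:target} pass from the first move to $gk$. Thus $gk\in\mathcal B$, as required. \qed

\end{document}
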